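# Non-uniqueness for the Navier–Stokes equations beyond the $L^2$ barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\alpha\in[1,\frac32)$ we enlarge the non-uniqueness region of Li and Tan for the two-dimensional Navier–Stokes equations with dissipation $(-\Delta)^\alpha$. The new region crosses the $L^2_{t,x}$ barrier: for $\alpha=1$ it contains $L^p_{t,x}$ for all $p<\frac73$. For the classical three-dimensional equations, the same scheme gives non-uniqueness from every smooth mean-free datum in $C_tL^p$ for all $p<3$ and in $C_tH^s$ for all $s<\frac12$. Both three-dimensional ranges are sharp.

## 1. Results

On $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, with $\mathbb P$ the Leray projector, consider

$$\partial_tu+(-\Delta)^\alpha u+\mathbb P\operatorname{div}(u\otimes u)=0,\qquad \operatorname{div}u=0.\tag{NS}$$

A weak solution is a field $u\in L^2_{t,x}$ that satisfies (NS) and its initial condition in the sense of distributions.

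**Known results in two dimensions.** For $\alpha=1$, Cheskidov and Luo [CL1, CL2] proved non-uniqueness in $L^\gamma_tL^\infty_x$ for $\gamma<2$ and in $C_tL^p_x$ for $p<2$. For $1\le\alpha<\frac32$, Li and Tan [LT] proved it in $L^\gamma_tL^p_x$ when

$$\frac{4\alpha-4}{\gamma}+\frac2p>2\alpha-1.\tag{1.1}$$

Du and Li [DL] added Sobolev versions and the region $\frac{2\alpha}\gamma+\frac{2\alpha-2}p>2\alpha-1$. Both boundary lines pass through $\gamma=p=2$, and both papers name this $L^2_{t,x}$-criticality as the obstacle to further progress.

For $\alpha=1$, cascade constructions reach the line $\gamma=2$. Miao, Nie and Ye [MNY] obtain $L^2_tL^p_x$, $p<\infty$, from $BMO^{-1}$ data. Cheskidov, Dai and Palasek [CDP] obtain the Type I rate from smooth data. For the forced equations see [MS].

**Known results in three dimensions, $\alpha=1$.** Uniqueness holds in $C_tL^3$ [FLT], hence in $C_tH^{1/2}$. From smooth data, non-uniqueness is known in $C_tH^s$ for a small $s>0$ [BV, BCV]. The problem of approaching $C_tL^3$ is recorded as open in [DL]. The exponent $\frac12$ was approached for the Euler equations in [BMNV].

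The recent constructions of non-unique Leray–Hopf solutions [HWY, HQSZ] start from singular data. Self-similar examples of this kind lie just below the critical spaces, but weak–strong uniqueness prevents them from branching off a smooth solution. For $BMO^{-1}$ and critical Besov classes see [CP, F].

**Theorem 1.** *Assume one of the following:*

- *(I) $d=2$, $1\le\alpha<\frac32$ and $\displaystyle\vartheta=4\alpha-4+\frac{(3-2\alpha)(2\alpha-1)}{2\alpha+1}$;*
- *(II) $d=3$, $\alpha=1$ and $\vartheta=0$.*

*Let $\tilde u$ be smooth, divergence-free and mean-free on $[0,T]\times\mathbb T^d$, and let $\varepsilon_*>0$. There is a mean-free weak solution $u$ with $u(0)=\tilde u(0)$ and the following properties.*

*(a) $u\in L^\gamma_tW^{s,p}_x$ whenever $\gamma,p\in[1,\infty]$, $s\ge0$ and*

$$\frac\vartheta\gamma+\frac dp\ \ge\ 2\alpha-1+s+\varepsilon_*.$$

*If $\gamma=\infty$, then $u\in C_tW^{s,p}_x$. Also $u\in H^{s_0}_{t,x}$ for some $s_0>0$.*

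*(b) $u(t)=\tilde u(t)$ whenever $\tilde u$ solves (NS) on $[t-\varepsilon_*,t]\cap[0,T]$. In particular, $\operatorname{supp}_tu$ lies in the $\varepsilon_*$-neighbourhood of $\operatorname{supp}_t\tilde u$.*

*(c) $\|u-\tilde u\|_{L^1_tL^2_x}\le\varepsilon_*$.*

Fix $\tilde u(0)$ and let $\tilde u$ equal different decaying shear flows near $t=T$. This gives the following.

**Corollary 2.** *Every smooth, divergence-free, mean-free datum has infinitely many weak solutions in each of these classes.*

1. *For $d=2$ and $1\le\alpha<\frac32$: $L^\gamma_tL^p_x$ with $\frac\vartheta\gamma+\frac2p>2\alpha-1$. This includes $L^p_{t,x}$ for $p<2+\frac{3-2\alpha}{2\alpha+1}$. For $\alpha=1$ it includes $L^\gamma_tL^2_x$ for every $\gamma<\infty$.*
2. *For $d=3$ and $\alpha=1$: $C_tL^p\cap C_tH^s$, for any $p<3$ and $s<\frac12$.*

Since $\vartheta>4\alpha-4$, part 1 strictly enlarges (1.1) for every $\alpha$ treated in [LT]. It does not fill the whole supercritical region, which would require $\vartheta=2\alpha$. Part 2 is sharp. Li and Tan also approximate $\tilde u$ in $L^\gamma_tL^p_x$. That cannot persist for $\gamma,p\ge2$, because weak solutions form a closed set in $L^2_{t,x}$.

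**Idea of the proof.** We replace an impulsive force by impulsive forces at a smaller scale. A freely decaying pipe flow of length $1$, width $h$ and speed $A$ exerts a total stress $A^2h^{2\alpha+d-1}$. A much smaller stress suffices to create it, and this is the source of the gain. The pipe has large Reynolds number, but it is slender, so its evolution can be computed to any order.

In three dimensions the axial velocity is almost a passive scalar. We create it in finely mixed form and then unmix it, which gives the sharp exponent. Starting different pipes at different times converts the gain into bounds uniform in time.

Several ingredients are borrowed: impulsive forces [S], Mikado flows [DS], gluing and temporal intermittency [BCV, CL1], freely decaying building blocks [CP, CDP], slowly varying large solutions [CGP], the passive third component [BD], and mixing by alternating shears [DEIJ]. The proof uses no theorem from these papers.

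## 2. Conventions

Put

$$\beta=2\alpha,\qquad\kappa=d+2-\beta,\qquad D=\beta-\vartheta,\qquad q=D/\kappa .$$

In case (I), $D=\frac{7-\beta}{\beta+1}$ and $\frac23<q<1$. In case (II), $D=2$ and $q=\frac23$. In both cases $D\le2\le\beta$ and $\kappa\le3$.

**Stresses.** A *stress* is a symmetric matrix field that is the sum of a bounded function of $(x,t)$ and finitely many *impulses* $S(x)\delta_{t_0}$. Its *mass* is its total variation in space-time. A field $u$ *has stress* $\sigma$ if the left side of (NS) equals $\mathbb P\operatorname{div}\sigma$. Velocities are smooth in $x$ and right-continuous in $t$. Write

$$P_t=e^{-t(-\Delta)^\alpha},\qquad \mathcal D\sigma(t)=\int_{[0,t]}P_{t-t'}\mathbb P\operatorname{div}\sigma(dt'),\qquad f\odot g=f\otimes g+g\otimes f .$$

If $b$ solves (NS) and $g=\mathcal D(\sigma-b\odot g-g\otimes g)$, then $b+g$ has stress $\sigma$.

*Magnification by $R$* is the symmetry that multiplies lengths by $R$, times by $R^\beta$ and velocities by $R^{1-\beta}$. It multiplies impulses by $R^{2-\beta}$ and masses by $R^\kappa$.

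**Parameters.** Exponents denoted by $C$ depend only on $d$ and $\beta$. We fix $\varepsilon>0$ small in terms of these exponents and $\varepsilon_*$. The large integer $\lambda_0$ is chosen last. Constants in $\lesssim$ may depend on $\varepsilon$ and the data, but not on $\lambda_0$ or the level $n$. A bound containing $\nabla^k$ is meant for every $k$, with a constant depending on $k$. Set $N=\varepsilon^{-2}$, $L_0=\lambda_0$ and

$$L_{n+1}=L_n^{1+\varepsilon},\quad\Gamma_n=L_n^{\varepsilon^2},\quad\eta_n=L_n^{-\varepsilon^3},\quad\Lambda_n=L_n^{\varepsilon^4},\quad\lambda_{n+1}=\lceil\Gamma_nL_n\rceil\lambda_n .$$

We usually omit the index $n$. Then

$$\log L\ll\Lambda,\quad\Lambda^C\ll\eta^{-1},\quad\eta^{-C}\ll\Gamma,\quad\Gamma^C\ll L^{\varepsilon},\qquad L\le\lambda\le L^{3/\varepsilon},\quad L\le\lambda_0\lambda^\varepsilon .$$

*Level-$n$ units* are obtained by magnifying by $\lambda_n$. Choose $\tau_n\in2^{\mathbb Z}$ with $\Lambda^4\le\tau_n\lambda^\beta<2\Lambda^4$. The intervals $[k\tau_n,(k+1)\tau_n)$ are the *windows* of level $n$.

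**Cells.** In level-$n$ units, tile the torus by unit cubes $Q_j$ centred at $j\in(\mathbb Z/\lambda\mathbb Z)^d$. Let $[f](j)$ be the supremum of $|f|$ on $Q_j$, and let $[f]_1(j)$ be its mass there. For time-dependent $f$, both are taken over the time interval under discussion. Using the distance on the torus, put

$$K=\langle j\rangle^{-d-1},\qquad G=\langle j\rangle^{-d-2},\qquad G_\Lambda=\Lambda^{-d}\langle j/\Lambda\rangle^{-d-2}.$$

Each of these kernels dominates its own convolution square up to a constant. We write $\|a\|_q^q=\sum_j|a(j)|^q$. This quantity is subadditive, and $\|G\|_q\lesssim1$. Ordering pairs of points by their distance from the point of evaluation gives, for $a\ge0$,

$$(K*a)^2\lesssim\|a\|_\infty\,G*a.\tag{2.1}$$

The kernels of $\nabla^kP_t$, $\partial_tP_t$ and $P_t\mathbb P\operatorname{div}$ are bounded, respectively, by constants times

$$t(t^{1/\beta}+|x|)^{-d-\beta-k},\qquad(t^{1/\beta}+|x|)^{-d-\beta},\qquad(t^{1/\beta}+|x|)^{-d-1}.\tag{2.2}$$

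Hence, on a window,

$$[P_tf]\le\Lambda^CG*[f],\qquad[\mathcal D\sigma]\le\Lambda^CK*[\sigma],\tag{2.3}$$

and likewise for $[\cdot]_1$. For times at most $1$, the factor $\Lambda^C$ can be replaced by a constant. Also $[\mathbb P\operatorname{div}S]\lesssim\sum_{k\le2}K*[\nabla^kS]$.

The Gagliardo–Nirenberg inequality on $Q_j$, with sufficiently many derivatives, gives

$$[f]_1\lesssim a\ \text{ and }\ \|\nabla^kf\|_\infty\lesssim L^{C'}\min a\quad\Longrightarrow\quad[\nabla^kf]\lesssim\Lambda^{1/2}a.\tag{2.4}$$

Here $C'$ may depend on $\varepsilon$, but not on $k$.

**Small solutions.** Choose an increasing sequence $M_k\ge1$ such that

$$|f|_*=\sum_{\mathbf a}\frac{\|\partial^{\mathbf a}f\|_\infty}{\mathbf a!\,M_{|\mathbf a|}^{|\mathbf a|}}$$

is bounded on $\{\tilde u(t)\}$. This is a translation-invariant Banach algebra norm, which we evaluate in the units in use. If $f$ has spectrum in $\{|\xi|\le4\}$, then $|f|_*\lesssim\|f\|_\infty$.

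Since $\Lambda^C\eta\ll1$, equations with data and background of size $O(\eta)$ are solved on a window by contraction. By (2.3), this works both in $|\cdot|_*$ and in the weighted norms $\sup_j[f]/(K*a)$. Derivative bounds follow by differentiating the equation. In particular, a solution of (NS) with $|u|\le\eta$ satisfies

$$[u]\le\Lambda^CK*[u(0)].\tag{2.5}$$

We will use the following *restart* operation. Suppose that on a window $|\hat u|_*\le\eta/2$, and that $\hat u$ has stress $E$ there with $|E|_*\le\varsigma\le\eta^5$. Solve $r=-\mathcal D(E+\hat u\odot r+r\otimes r)$. Then $\hat u+r$ solves (NS) on the window with the same initial value, and $|r|_*\le\Lambda^C\varsigma$. Setting $r$ back to zero at the right endpoint creates an impulse of norm at most $\Lambda^C\varsigma$.

## 3. The iteration

Extend $\tilde u$ smoothly to a longer time interval, so that $T$ is an integer. We take $|\cdot|_*$ adapted to the extension. For $d=3$ define the Morrey norm

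$$\|a\|_{\mathcal M}=\sup_{j_0,\ r\ge1}r^{-5/2}\sum_{|j-j_0|\le r}|a(j)|\ \lesssim\ \|a\|_6 .$$

A *state of level $n$* is a mean-free field $u_n$ that solves (NS) on each window $I\subset[0,T)$ and jumps by $\mathbb P\operatorname{div}S_I$ at its left endpoint. It comes with numbers $m_I\in[0,1]$, with $m_I=0$ on the first window. In level-$n$ units, with $U_I=[u_n]$ taken over $I$, we require:

- **(H1)** $|u_n(t)|_*\le\eta$ and $|S_I|_*\le\eta^4m_I$.
- **(H2)** $\big\|[S_I]+U_I\,(K*[S_I])\big\|_q^q\le m_I^qL^3$.
- **(H3)** If $d=3$, then $\|U_I\|_{\mathcal M}\le L^{1/2}$.

Call $I$ *active* if $m_I>0$. The number $\mathsf M_n=\lambda^{-\kappa}\sum_I\|[S_I]\|_1$ bounds the total mass of the stress in the original units.

**Proposition 3.** *Every state of level $n$ gives rise to a state of level $n+1$ with the following properties, in the original units.*

- **(P1)** *For $t\in I$, $0\le s\le2$ and $1\le p\le\infty$,*
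$$\|(u_{n+1}-u_n)(t)\|_{W^{s,p}}\le L^Cm_I\lambda^{s+\beta-1-d/p}.$$
- **(P2)** *The new windows $I'$ satisfy $\sum m_{I'}^\varepsilon\le L^{D+4\varepsilon}\sum m_I^\varepsilon$. Each active $I'$ lies in an active $I$ or immediately follows one.*
- **(P3)** $\|u_{n+1}-u_n\|_{L^2_{t,x}}^2+\mathsf M_{n+1}\le\Gamma(\mathsf M_n+1)$.

**Proof of Theorem 1 from Proposition 3.** We may assume $\varepsilon_*$ is small. Fix $t_*\le\varepsilon_*/4$ so small that the solution $u^k$ with $u^k(kt_*)=\tilde u(kt_*)$ exists in $|\cdot|_*$ for time $2t_*$ and stays uniformly within $\varepsilon_*/(2T)$ of $\tilde u$. Pass from $u^{k-1}$ to $u^k$ with a smooth cutoff on $[kt_*,kt_*+\lambda_0^{-1}]$.

The resulting field $\hat u$ has a stress of norm $O(\lambda_0)$, supported in these transition intervals. To see this, apply the usual symmetric inverse divergence to $u^k-u^{k-1}$. In level-$0$ units, $\hat u$ is $O(\lambda_0^{1-\beta})$ and its stress is $O(\lambda_0^{3-2\beta})$. Restart on each window, and put $m_I=1$ if $S_I\ne0$ and $m_I=0$ otherwise. There are only $\lambda_0^d\le L_0^3$ cells, so this is a state. It has $\sum m_I\le\lambda_0^2$ and $\mathsf M_0\le\Gamma_0$.

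Iterate Proposition 3. By (P2), $\sum m_I^\varepsilon\le\lambda_0^2\lambda_n^{D+4\varepsilon}$ at level $n$. Hence (P1) gives

$$\|u_{n+1}-u_n\|_{L^\gamma_tW^{s,p}_x}\le\lambda_0^C\,\lambda_n^{\,s+\beta-1-d/p-\vartheta/\gamma+C\varepsilon}.\tag{3.1}$$

All exponents in (a) have $s<2$. If $C\varepsilon<\varepsilon_*/2$, then (3.1) is summable for all of them, even after a slight increase of $s$. Since $D<\kappa$, they include $\gamma=p=2$ with some $s>0$.

By (H2), $\mathsf M_n\le\lambda_0^C\lambda_n^{D-\kappa+C\varepsilon}\to0$. So $u=\lim u_n$ is a weak solution, and it equals $u^0$ near $t=0$.

The convergence is uniform in time in $L^1_x$, and the jumps of $u_n$ tend to zero in $H^{-4}$. Thus $u\in C_tH^{-4}$, and compact embedding gives the continuity in (a). The equation gives $\partial_tu\in L^1_tH^{-4}$. Interpolating with $u\in L^2_tH^s$ gives $u\in H^{s_0}_{t,x}$.

By (P2), $u$ differs from $\hat u$ only at times at most $4\tau_0$ after the support of the stress of $\hat u$. This proves (b). It also gives

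$$\|u-\hat u\|_{L^1_tL^2_x}\lesssim\lambda_0^{-1/2}\|u-\hat u\|_{L^2_{t,x}}.$$

By (P3), $\|u_{n+1}-u_n\|_{L^2_{t,x}}\le\lambda_n^{C\varepsilon^2}$. By (3.1), the same norm is at most $\lambda_0^C\lambda_n^{-(\kappa-D)/4}$. Take the geometric mean with weight $\sqrt\varepsilon$ on the second bound, and sum over $n$. This gives $\|u-\hat u\|_{L^2_{t,x}}\lesssim\lambda_0^{C\sqrt\varepsilon}$, and (c) follows for large $\lambda_0$. ∎

## 4. The pipe lemma

Work in level-$n$ units on a time interval translated to $[0,1]$. *Grid times* are the endpoints of the windows of level $n+1$. Their spacing $\tau'$ satisfies $\tau'\le\Gamma^{-1}L^{-\beta}$.

For $l\ge1$ define $a_*,R,A,h$ by

$$a_*=\eta^2(l/L)^\kappa,\qquad R=L/l,\qquad A=l^{\beta-1},\qquad A^2h^{\beta+d-1}=1 .$$

Then $1/l\le h\le Ah^d=h^{(d+1-\beta)/2}$. Let $l_0=\eta^{-C}$ be the value of $l$ for which $Ah^d=\eta^4$.

A *batch* consists of a unit vector $e$, grid times $t_j\in[0,\frac18]$, and a nonzero sequence $a\ge0$ with $\|a\|_q^q\le\eta^{-3}L^3$. It must be of one of two kinds.

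- *Pipe batch:* $l\ge l_0$, $a_*\le\eta^3$, and every nonzero $a_j$ lies in $[a_*/\Lambda,a_*]$.
- *Point batch:* $l=l_0$ and $a_j\le a_*$ for all $j$. In this case we redefine $h=A=1$.

Put $\bar a=a/a_*$, and note that $R\ge\eta^{-1/3}$. *Pipe units* are obtained by a further magnification by $R$. In these units $z$ is the coordinate along $e$ and $y$ the transverse coordinate, measured from the centre of the cell under discussion. Formulas on $\mathbb R^d$ are understood to be periodized.

Let $\mathsf n=\lceil\eta^{-6}hl\rceil$ for two-dimensional pipes, and $\mathsf n=\lceil\eta^{-6}\rceil$ otherwise. In all cases the definition of $D$ gives

$$\mathsf n\,h^{d-1}l^d\le\eta^{-C}l^D.\tag{4.1}$$

A *train* is a sequence of impulses at $\mathsf n$ consecutive grid times. Put $\pi=\mathsf n^{-1}\sum_{k<\mathsf n}\delta_{k\tau'}$. In pipe units, a train lasts at most $\eta^5h^\beta$ for two-dimensional pipes and at most $\eta^5l^{-\beta}$ otherwise.

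**Lemma 4.** *Let $\|\nabla^kb\|_\infty\lesssim\eta$ on $[0,1]$. For every batch there are $g,F,E$ with*

$$g=\mathcal D\Sigma,\qquad\Sigma=F+E-b\odot g-g\otimes g,$$

*and with the following properties.*

- **(B1)** *$\Sigma=-\sum_j\nu_j\,e\otimes e+\Sigma'$, where $\nu_j\ge0$ is a measure of mass $a_j$ on $Q_j\times[0,1]$, and*
$$[\Sigma']_1\le\Lambda^C\big(\eta\,G*a+[b]\,(K*a)\big).$$
*The masses of $F$ and $g\otimes g$ are $\lesssim\|a\|_1$.*
- **(B2)** *$\|E\|_\infty\le L^{-N}\|a\|_\infty$, and*
$$[\nabla^kg]\lesssim\Lambda^CL^{\beta-1}(\Lambda^6L)^k\,K*\bar a,\qquad[\nabla^kg(1)]\lesssim\Lambda\,K*a.$$
- **(B3)** *$F=\sum_jF_j$. Each $F_j$ consists of at most $\eta^{-4}$ disjoint trains in $[0,\frac14]$, whose offsets from $t_j$ do not depend on $j$. In pipe units, each impulse of $F_j$ is bounded by*
$$\Lambda^C\eta^6l^{\beta-2}\,\bar a_j\,\langle(z,y/h)\rangle^{-20}.$$
- **(B4)** *If $d=3$, then in pipe units $\int_{B_r}|g(t)|\le\eta^{-C}l\,r^{5/2}$ for all balls $B_r$ and all $t$.*

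We work in pipe units until the end of §4.4. Cells now have side $R$, the time interval is $[0,R^\beta]$, and $|\nabla^kb|\lesssim\eta R^{1-\beta}$. The required masses are $\eta^2\bar a_j$.

### 4.1 Estimates for slender fields

Put $\varpi=K*\bar a$, so that $\varpi\lesssim1$ and $K*\varpi\lesssim\varpi$. In a pipe batch, $\varpi\ge\Lambda^{-1}$ on every cell with $a_j\neq0$. Define

$$\|f\|_{r,p}=\sup_j\varpi(j)^{-1}\|f\|_{L^r_tL^p_x(Q_j)},\qquad Z=\Lambda^{-6}(\partial_z,\ l^{-1}\nabla_y),\qquad B=h^{-\beta/2}.$$

Impulses are allowed when $r=1$. Hölder's inequality holds for these norms up to a constant.

Write $f\in\varsigma L^rL^p$ if $\|Z^{\mathbf a}f\|_{r,p}\lesssim_{\mathbf a}\varsigma$ for every multi-index $\mathbf a$. For a vector field $f=f_ze+f_\perp$, write $f=\mathcal O(\varsigma)$ if

$$f\in\varsigma L^2L^2\ \cap\ \varsigma B\,L^\infty L^2\ \cap\ \varsigma A\,L^\infty L^\infty\qquad\text{and}\qquad f_\perp\in\varsigma L^2L^\infty .$$

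An operator has *type* $k\in\{0,1,2\}$ if it is a Duhamel integral with symbol $e^{-(t-t')|\xi|^\beta}\xi_z^k\,\mathsf m(\xi)$, where $\mathsf m$ is smooth away from $0$ and homogeneous of degree $1-k$.

Decompose such an operator into dyadic frequencies $M$, treating all frequencies below $1/R$ as one piece with $M=1/R$. For $r\le\bar r$ and $p\le\bar p$, the piece at frequency $M$ maps the class $L^rL^p$ to the class $L^{\bar r}L^{\bar p}$ with the factor

$$\Lambda^CM^{-\beta(1+1/\bar r-1/r)}\cdot\begin{cases}M^{1-k+(d-1)(1/p-1/\bar p)},&M\ge1,\\ M^{1+d(1/p-1/\bar p)},&M\le1.\end{cases}\tag{4.2}$$

To prove this for $M\ge1$, put $\partial_z^k$ on the input. The remaining kernel is bounded by a constant times $M^{d+1-k}e^{-cM^\beta t}\langle Mx\rangle^{-20}$. Apply Young's inequality in $t$ and $y$. In $z$, use

$$\|f\|_{L^{\bar p}_zL^p_y}\lesssim\|f\|_p+\|\partial_zf\|_p.$$

For $M\le1$, use Young's inequality in all variables. The kernel of the lowest piece is $\lesssim R^{-d-1}\langle x/R\rangle^{-d-1}$. After a smooth partition of unity at scale $R$, the contribution of cell $j'$ to cell $j$ always carries a factor $K(j-j')$, so the weight is preserved. This proves (4.2).

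For $M\ge\Lambda^6l$, one more $Z$-derivative gains the factor $\Lambda^6l/M$. Thus a bound that is uniform in $M$ can be summed with a loss of $\log L$. In particular, let $(r,\bar r)$ be $(1,2)$ or $(2,\infty)$. Then, with a loss of $\Lambda^C$:

- the frequencies $M\ge1$ are bounded if $1/p-1/\bar p\le k/2$;
- the frequencies $M\le1$ are bounded if $1/p-1/\bar p\ge\frac12$, and for all $p\le\bar p$ if $\beta=2$.

Let $H$ be the Duhamel integral of $P_t$. For a field $X\perp e$,

$$\mathcal D(X\odot e)=e\,H\operatorname{div}X+\mathcal BX,\qquad\mathcal BX=H\partial_z\big(\mathbb PX-\nabla\Delta^{-1}\operatorname{div}X\big).\tag{4.3}$$

The operator $\mathcal B$ has type $1$. The operator $f\mapsto\mathcal D(f\,e\otimes e)$ also has type $1$, and its transverse part $-H\nabla_y\Delta^{-1}\partial_z^2$ has type $2$.

**Lemma 5.** *If $f,f'=\mathcal O(1)$, then $\mathcal D(f\odot f')=\mathcal O(\Lambda^C)$ and $\mathcal D(b\odot f)=\mathcal O(\Lambda^C\eta)$.*

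*Proof.* By Hölder's inequality, the components of $f\odot f'$ lie in the following classes.

| Components | Classes |
|---|---|
| all | $L^1L^1\cap B\,L^2L^1\cap A\,L^2L^2$ |
| $z{\perp}$ and ${\perp}{\perp}$ | $L^1L^2\cap B\,L^2L^2\cap A\,L^2L^\infty$ |
| ${\perp}{\perp}$ | $L^1L^\infty$ |

For $M\le1$, the first row gives all four required bounds. For $M\ge1$, the three bounds on the whole field follow from the first row with $k=1$ for the $zz$ component, and from the second row with $k=0$ for the others. The transverse $L^2L^\infty$ bound follows from the first class in each row, with $k=2,1,0$ for the $zz$, $z{\perp}$ and ${\perp}{\perp}$ components respectively.

By (4.2), $\mathcal D$ preserves each class $L^rL^p$ with the factor $\Lambda^CR^{\beta-1}$. This handles $b\odot f$, except for the transverse $L^2L^\infty$ bound on $\mathcal D(f_z\,b\odot e)$. That operator has type at least $1$, so it maps $L^2L^2$ to $L^2L^\infty$ with the same factor. ∎

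### 4.2 Points and two-dimensional pipes

For each kind of batch we choose a first stress $F^0=\sum_jF_j^0$, with $F^0_j=0$ if $a_j=0$.

**Points.** Let $\phi\ge0$ be a bump of integral one in the unit ball, and put

$$F_j^0=-\eta^2\bar a_j\,\pi(t-t_j)\,\phi(z,y)\,e\otimes e.$$

For $t\ge t_j$, (2.2) bounds $\mathcal DF_j^0$ and its derivatives by a constant times

$$\eta^2\bar a_j\big(1+(t-t_j)^{1/\beta}+|(z,y)|\big)^{-d-1}.$$

Since $\beta<d+2$, this gives $\mathcal DF^0=\mathcal O(\eta^2)$.

**Pipes for $d=2$.** Let $\phi\ne0$ be a real Schwartz function with spectrum in $\{|\xi_z|\le1\le|\xi_y|\le2\}$. Put

$$F_j^0=c_j\,\pi(t-t_j)\,h\,\phi(z,y/h)\,e^\perp\odot e,\qquad\theta_j=(\mathcal DF_j^0)_z .$$

Integration by parts in the variables $(\xi_z,h\xi_y)$ gives, for $t\ge t_j$,

$$|Z^{\mathbf a}\theta_j|+h^{-1}|Z^{\mathbf a}(\mathcal DF_j^0)_\perp|\lesssim c_j\,e^{-c(t-t_j)/h^\beta}\langle(z,y/h)\rangle^{-20}.$$

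By Plancherel, $\|\theta_j\|_{L^2_{t,x}}$ is comparable to $c_jh^{(\beta+1)/2}=c_j/A$. Since $R\gg1$, we can choose $c_j\lesssim\eta A$ so that

$$\int\!\!\int_{Q_j}\theta_j^2=\eta^2\bar a_j.\tag{4.4}$$

Using $h\le\eta^4$ and $R\ge\eta^{-1/3}$, we obtain

$$\mathcal DF^0=\mathcal O(\Lambda\eta),\qquad\Big\|\mathcal DF^0-e\sum_j\theta_j1_{Q_j}\Big\|_{2,2}\le\eta^2.\tag{4.5}$$

### 4.3 Three-dimensional pipes

Here $\beta=2$, $A=l=h^{-2}$, $B=h^{-1}$ and $h\le\eta^4$.

**The stirring field.** First consider one pipe, starting at time $0$. Write $y=(y_0,y_1)$, with unit vectors $e_0,e_1$, and read their indices modulo $2$. Put $\mu_i=\Lambda^{i+1}/h$ for $0\le i\le i_*$, where $i_*$ is maximal with $\mu_{i_*}\le l$. Then $1\le i_*\le\varepsilon^{-4}$.

Starting at time $\eta^4l^{-2}$, take consecutive intervals $J_{i_*},\dots,J_1$, in this order, with $|J_i|=\Lambda^{-1}\mu_i^{-2}$. Let $\varphi_i\ge0$ be a standard bump of integral one on $J_i$. Let $\chi$ be a standard cutoff in $(z,y/h)$, equal to one for $|(z,y/h)|\le2$. On $J_i$ define

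$$f=-\varphi_i(t)\,\chi\,\mu_{i-1}^{-1}\mu_i^{-2}\sin(\mu_iy_i),\qquad\Psi=\partial_{y_i}f\;e_i\odot e_{i-1}-2\partial_{y_{i-1}}f\;e_i\otimes e_i,$$

$$V=\operatorname{div}\Psi=e_{i-1}\,\partial_{y_i}^2f-e_i\,\partial_{y_i}\partial_{y_{i-1}}f,\qquad\Xi_0=(\partial_t-\Delta)\Psi .$$

At all other times these fields are zero. Then $V$ is transverse and divergence-free, and $V=\mathcal D\Xi_0$. On $J_i$,

$$|V|\lesssim\Lambda^2\mu_i,\qquad|\Xi_0|\lesssim\Lambda^3\mu_i^2,\tag{4.6}$$

and each $Z$-derivative gains $\Lambda^{-6}$. Where $\chi=1$, the flow of $V$ across $J_i$ is the shear

$$\Phi_i:\ y_{i-1}\mapsto y_{i-1}+\mu_{i-1}^{-1}\sin(\mu_iy_i).$$

The total displacement is $O(h/\Lambda)$.

**Unmixing.** Let $\zeta_0=\phi(z,y/h)\cos(\mu_0y_0)$, with $\phi\neq0$ a bump in the unit ball. Put $\zeta_i=\zeta_{i-1}\circ\Phi_i$. By the chain rule, $|\partial_z^{k'}\nabla_y^k\zeta_i|\lesssim\mu_i^k$. We claim that

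$$\|\partial_{y_i}\zeta_i\|_2\gtrsim\mu_ih.\tag{4.7}$$

This is clear for $i=0$. The map $\Phi_i$ preserves volume and the coordinate $y_i$, so

$$\|\partial_{y_i}\zeta_i\|_2\ge\Lambda\big\|\cos(\mu_iy_i)\,\partial_{y_{i-1}}\zeta_{i-1}\big\|_2-O(\mu_{i-1}h).$$

One integration by parts shows that the square of the norm on the right is

$$\tfrac12\|\partial_{y_{i-1}}\zeta_{i-1}\|_2^2+O(\Lambda^{-1}\mu_{i-1}^2h^2).$$

This proves (4.7) by induction.

With $i=i_*$, put $X=-\pi(t)\,\mu_i^{-2}\,\partial_{y_i}\zeta_i\;e_i$. Let $\theta$ vanish for $t<0$ and solve

$$\partial_t\theta+V\cdot\nabla\theta-\Delta\theta=\operatorname{div}X .$$

The maximum principle and the energy inequality give $\|\theta\|_\infty\lesssim1$ and $\|\theta(t)\|_2\lesssim h$.

Let $\zeta$ solve $\partial_t\zeta+V\cdot\nabla\zeta=0$, with $\zeta=\zeta_0$ after $J_1$. Then $\zeta=\zeta_{i_*}$ before $J_{i_*}$, and $\|\Delta\zeta\|_2\lesssim\mu_i^2h$ on $J_i$. For a time $\Lambda^{-1}\mu_0^{-2}=\Lambda^{-3}h^2$ after $J_1$, testing the equation against $\zeta$ gives

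$$\int\theta(t)\zeta_0=\mu_{i_*}^{-2}\|\partial_{y_{i_*}}\zeta_{i_*}\|_2^2+\int_0^t\!\!\int\theta\,\Delta\zeta\ \gtrsim\ h^2,$$

because the last integral is $O(h^2/\Lambda)$. The integral of $\theta^2$ over time and the cell is therefore $\gtrsim\Lambda^{-3}h^4$.

Now translate this construction to every cell with $a_j\ne0$, starting at time $t_j$. Multiply $X$ and $\theta$ by constants $c_j\le\Lambda^2\eta A$ so that (4.4) holds. Call the results $V_j,X_j,\theta_j$. From now on $V,\Xi_0,X$ denote the sums over $j$. Put $\Theta=\sum_j\theta_j$ and $F^0=X\odot e$.

We have $X\in\Lambda^C\eta h^{2/p}L^1L^p$ and $\operatorname{div}X\in\Lambda^C\eta Ah^{2/p}L^1L^p$. By (4.2) and (4.3),

$$e\,H\operatorname{div}X=\mathcal O(\Lambda^C\eta),\qquad\mathcal DF^0-e\,H\operatorname{div}X=\mathcal O(\Lambda^Ch).\tag{4.8}$$

By (4.6),

$$V\in\Lambda^Ch^{1+2/p}L^1L^p\ \cap\ \Lambda^Ch^{2/p}L^2L^p,\qquad V=\mathcal O(\Lambda^C).\tag{4.9}$$

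The field $V$ is not small. We treat its action on axial and on transverse perturbations separately.

**Axial perturbations.** Put $\mathcal A\theta=H\operatorname{div}(V\theta)$. This is a Volterra operator, so $1+\mathcal A$ is invertible on bounded functions.

**Lemma 6.** *If $f\in L^\infty L^\infty$, then $(1+\mathcal A)^{-1}f\in\Lambda^4L^\infty L^\infty$.*

*Proof.* Let $H_V$ be the Duhamel integral of $\partial_t+V\cdot\nabla-\Delta$, so that $(1+\mathcal A)H_V=H$. We first show that

$$\|H_Vf\|_{\infty,\infty}\lesssim\|f\|_{1,\infty}.\tag{4.10}$$

Let $\theta=H_Vf$, and let $\varphi$ be the periodization of $\langle x/R-j\rangle^{-4}$. Then

$$\big(\partial_t+(V+2\nabla\log\varphi)\cdot\nabla-\Delta+O(R^{-2})\big)(\varphi\theta)=\varphi f+\theta\,V\cdot\nabla\varphi .$$

Apply the maximum principle, and bound the supremum of the right side by the sum of its suprema over cells. On every cell, $\|V\|_{L^1_tL^\infty_x}\lesssim h$. Since $K*\varpi\lesssim\varpi$, we get

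$$\|\theta\|_{\infty,\infty}\lesssim\|f\|_{1,\infty}+h\|\theta\|_{\infty,\infty}.$$

This proves (4.10).

Let $V_{j,i}$ be the part of $V_j$ on $t_j+J_i$. Put $s_i=\Lambda^{-6}\mu_i^{-2}$ and

$$\mathcal E\theta=\sum_{j,i}\operatorname{div}P_{s_i}(V_{j,i}\theta),\qquad\mathcal A'=\mathcal A-H\mathcal E.$$

We have $\|\nabla P_s\|_{L^1}\lesssim s^{-1/2}$ and $\int_0^\infty\|\nabla(P_t-P_{t+s})\|_{L^1}dt\lesssim s^{1/2}$. For $s,t\le R^2$, the corresponding bounds between cells carry the factor $K(j-j')$. Hence (4.6) gives

$$\|\mathcal E\theta\|_{1,\infty}\lesssim\Lambda^4\|\theta\|_{\infty,\infty},\qquad\|\mathcal A'\theta\|_{\infty,\infty}\lesssim\Lambda^{-1}\|\theta\|_{\infty,\infty}.$$

Since $(1+\mathcal A)(1-H_V\mathcal E)=1+\mathcal A'$, the inverse of $1+\mathcal A$ has norm $\lesssim\Lambda^4$.

Finally, for $\mathbf a\ne0$, (4.6) and $\|\nabla P_t\|_{L^1}\lesssim t^{-1/2}$ give

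$$\|H\operatorname{div}(\theta\,Z^{\mathbf a}V)\|_{\infty,\infty}\lesssim\Lambda^{-4}\|\theta\|_{\infty,\infty}.$$

Differentiating $\theta+\mathcal A\theta=f$ now proves the derivative bounds by induction. ∎

If $\theta\in A\,L^\infty L^\infty$, then by (4.9), up to a factor $\Lambda^C$,

$$\theta V\in h\,L^1L^1\cap L^1L^2\cap L^2L^1\cap B\,L^2L^2\cap A\,L^2L^\infty .$$

Therefore (4.2) gives

$$e\,\mathcal A\theta=\mathcal O(\Lambda^C),\quad\mathcal B(\theta V)=\mathcal O(\Lambda^C),\quad e\,(\mathcal B(\theta V))_z=\mathcal O(\Lambda^Ch),\quad\mathcal B(\theta V)\in\Lambda^Ch\,L^2L^2.\tag{4.11}$$

For a vector field $f$, let $\theta=(1+\mathcal A)^{-1}f_z$ and define

$$\mathcal Rf=\theta e+f_\perp-(\mathcal B(\theta V))_\perp,\qquad\mathcal Sf=e\,(\mathcal B(\theta V))_z .$$

By (4.3), the field $\omega=\mathcal Rf$ satisfies

$$\omega+\mathcal D(\omega_zV\odot e)=f+\mathcal Sf.\tag{4.12}$$

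By Lemma 6, (4.11) and the identity $\theta=f_z-\mathcal A\theta$,

$$f=\mathcal O(1)\quad\Longrightarrow\quad\mathcal Rf=\mathcal O(\Lambda^C),\quad\mathcal Sf=\mathcal O(\Lambda^Ch).\tag{4.13}$$

Next we identify the leading term. We have $\theta_j=H\operatorname{div}(X_j-V_j\theta_j)$. The field in parentheses has mass at most $\Lambda^Ch$ and is supported within $O(1)$ of the centre of $Q_j$. Outside $Q_j$, therefore, $|\nabla^k\theta_j|\lesssim\Lambda^Ch\,|(z,y)|^{-4}$. It follows that

$$e\big((1+\mathcal A)\Theta-H\operatorname{div}X\big)=e\,H\operatorname{div}\sum_jV_j(\Theta-\theta_j)=\mathcal O(\Lambda^Ch).$$

Together with (4.8), (4.11) and (4.13), this gives

$$\Big\|\mathcal R\mathcal DF^0-e\sum_j\theta_j1_{Q_j}\Big\|_{2,2}\le\Lambda^Ch\le\eta^2.\tag{4.14}$$

**Transverse perturbations.** Collect the remaining terms involving $V$ in

$$\Xi(\omega)=\Xi_0+V\otimes V+V\odot(b+\omega_\perp).$$

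We cancel these by slightly delayed trains. Divide each $t_j+J_i$ into equal intervals $J$ of length between $\frac12\eta^4\mu_i^{-2}$ and $\eta^4\mu_i^{-2}$, in the same way for all $j$. Let $t_J$ be the first grid time after $J$. For a stress $\Xi$ supported like $\Xi(\omega)$, put

$$\Pi\Xi=\sum_j\sum_J\pi(t-t_J)\int_JP_{t-t'}\big(1_{Q_j}\Xi(t')\big)\,dt'.$$

Consider the part of $\Xi$ belonging to one pair $(j,i)$. By the semigroup property, its contribution to $\mathcal D(1-\Pi)\Xi$ is the Duhamel integral with an extra factor $c(t,t')\in[0,1]$. This factor vanishes for $t-t'>3\eta^4\mu_i^{-2}$. By (2.2), the operator has norm $\lesssim\eta^2/\mu_i$ on every class $L^rL^p$. Hence (4.6) gives

$$\mathcal D(1-\Pi)\Xi(0)=\mathcal O(\Lambda^C\eta^2),\qquad\mathcal D(1-\Pi)(V\odot\omega_\perp)=\mathcal O(\Lambda^C\eta^2)\ \text{ if }\ \omega=\mathcal O(1).\tag{4.15}$$

### 4.4 Proof of Lemma 4

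For points and two-dimensional pipes, set $V=0$, $\Xi=0$, $\mathcal S=0$ and $\mathcal R=\mathrm{Id}$. In all cases define $f_0=\mathcal DF^0$, $\omega_k=\mathcal Rf_k$ and

$$f_{k+1}=f_0-\mathcal Sf_k-\mathcal D\big((1-\Pi)\Xi(\omega_k)+b\odot\omega_k+\omega_k\otimes\omega_k\big).$$

We have $f_0=\mathcal O(\Lambda^C\eta)$. Lemma 5, (4.13) and (4.15) give, by induction,

$$f_{k+1}-f_k=\mathcal O\big((\Lambda^C\eta)^{k+2}\big).\tag{4.26}$$

Each step loses derivatives, so we do not pass to a limit. Instead fix $k$ large, depending only on $\varepsilon$, and set

$$\tilde g=V+\omega_k,\qquad F=F^0+\Pi\Xi(\omega_k),\qquad\Sigma=F-b\odot\tilde g-\tilde g\otimes\tilde g,\qquad g=\mathcal D\Sigma .$$

By (4.12) and $V=\mathcal D\Xi_0$, we have $g-\tilde g=f_{k+1}-f_k$. Hence

$$E=b\odot(g-\tilde g)+g\otimes g-\tilde g\otimes\tilde g$$

is as small as (B2) requires. Also $g=\mathcal O(\Lambda^C)$, which gives the bound on $\nabla^kg$ in (B2) after rescaling.

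*Proof of (B3).* For $F^0$, this follows from the definitions and the choice of $\mathsf n$. By (4.9) and the transverse $L^2L^\infty$ bound, $\|\Xi(\omega_k)\|_{1,\infty}\le\Lambda^C$. This stress is supported where $|(z,y/h)|\lesssim1$, and the heat kernels in $\Pi$ have width at most $h$. So each impulse of $\Pi\Xi(\omega_k)$ has the required size and decay. There are $O(\eta^{-4}/\Lambda)$ intervals $J$ for each $j$.

*Proof of (B4).* For $r\le1$, use the $L^\infty L^\infty$ bound. For $1\le r\le R$, use the $L^\infty L^2$ bound. For $r\ge R$, the latter gives

$$\int_{B_r}|g(t)|\le\Lambda^CBR^{3/2}(r/R)^{5/2}\|\varpi\|_6 .$$

Now $\|\varpi\|_6^6\lesssim\|\bar a\|_q^q\le\eta^{-C}L^3R^2$ and $B\le l^{1/2}$. Since $L^{1/2}R^{-2/3}\le l^{1/2}$, (B4) follows.

*Proof of (B1).* For pipes let $\nu_j=\theta_j^21_{Q_j}\,dx\,dt$. By (4.5), (4.9), (4.14) and the bound on $f_{k+1}-f_k$,

$$\Big\|g-e\sum_j\theta_j1_{Q_j}\Big\|_{2,2}\le\Lambda^C\eta^2.$$

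Hence, by (2.1),

$$\Big[g\otimes g-\sum_j\nu_j\,e\otimes e\Big]_1\le\Lambda^C\eta^3\varpi^2\le\Lambda^C\eta^3\,G*\bar a .$$

The stress $F$ obeys the same bound, because $F_j$ has mass at most $\Lambda^CAh^d\le\Lambda^C\eta^4$ and decays rapidly.

For points, define $\nu_j$ by $F_j^0=-\nu_j\,e\otimes e$. Here $g=\mathcal O(\Lambda^C\eta^2)$, so $[g\otimes g]_1\le\Lambda^C\eta^4G*\bar a$.

Return to level-$n$ units. In both cases, (2.3) gives $[g]_1\lesssim K*a+\eta K*[g]_1$, and hence $[g]_1\lesssim K*a$. This bounds $b\odot g$ and proves (B1).

*The bound on $g(1)$.* All sources involving $F^0$ or $V$ vanish after time $\frac14$. We claim that for each $i\le k$ there are $T_i<\frac12$ and $C_i'$ such that every spatial derivative of $\omega_i$ is $\lesssim L^{C_i'}\|a\|_\infty$ on $[T_i,1]$. The exponent $C_i'$ does not depend on the order of the derivative.

For $i=0$, this follows from smoothing by $P_t$. For the inductive step, take $T_{i+1}>T_i$ and split the Duhamel integrals at $T_i$. On the earlier part, put the derivatives on the kernel. On the later part, put them on the stress.

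The same splitting bounds all derivatives of $S_g=\int P_{1-t}\Sigma(dt)$ by constants times $L^{C'}\|a\|_\infty$. Moreover $[S_g]_1\lesssim K*a$ and $\min K*a\gtrsim\lambda^{-d-1}\|a\|_\infty$. Apply (2.4), and use $g(1)=\mathbb P\operatorname{div}S_g$. This completes (B2). ∎

## 5. Proof of Proposition 3

We leave inactive windows unchanged. Fix an active window $I$, translate its left endpoint to $0$, and use level-$n$ units. Write $u,S,U,m$ for $u_n,S_I,U_I,m_I$.

### Step 1. A majorant

Put

$$\rho=\Lambda^{d+1}G_\Lambda*\big([S]+\eta^{-1}U\,(K*[S])\big)+m\lambda^{-10}.$$

Since $U\le\eta$, we have $K*\rho\le\Lambda^C(K*[S]+m\lambda^{-10})$. Together with (H1) and (H2), this gives

$$G_\Lambda*\rho\lesssim\rho,\qquad G*\rho+\eta^{-1}U\,(K*\rho)\le\Lambda^C\rho,\tag{5.1}$$

$$\rho\le\Lambda^C\eta^4m,\qquad\|\rho\|_q^q\le\eta^{-2}m^qL^3.\tag{5.2}$$

By (2.4), $[\nabla^kS]\lesssim\rho$.

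### Step 2. Removing the impulse

We construct a perturbation $w$ with $w(0)=-\mathbb P\operatorname{div}S$. This cancels the jump of $u$. We then drive $w$ almost to zero in finitely many stages.

Suppose that at the start of a stage, translated to time $0$,

$$w(0)=-\mathbb P\operatorname{div}\hat S,\qquad[\nabla^k\hat S]\lesssim\hat\rho,$$

where $\hat\rho\le\rho$ is a positive constant multiple of $\rho$.

Let $e$ range over the coordinate vectors and their normalized pairwise sums and differences. Modulo multiples of the identity, we can write

$$-\int_{Q_j}\hat S=\sum_ea_j^e\,e\otimes e,\qquad0\le a_j^e\lesssim\hat\rho(j).$$

Indeed, the sums and differences match the off-diagonal entries with nonnegative coefficients. Adding a multiple of the identity then makes the remaining diagonal nonnegative.

Split each sequence $a^e$ according to size into one point batch and $O(\varepsilon^{-4})$ pipe batches. This is possible by (5.2). Run the nonzero batches on consecutive unit time intervals, and then wait until time $\Lambda^\beta$. The start times $t_j$ are specified in Step 3.

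More precisely, write $w=v+g$. Initially $v=w(0)$. On each interval, let $b=u+v$ solve (NS), and let $g$ be given by Lemma 4. At the end of the interval, add the final value of $g$ to $v$. During the wait, $g=0$.

The field $v$ is the linear evolution of boundedly many jumps, minus $\mathcal D(u\odot v+v\otimes v)$. By (B2) and contraction,

$$[\nabla^kv]\lesssim\Lambda^CK*\hat\rho.\tag{5.3}$$

In particular, every $b$ satisfies the hypothesis of Lemma 4.

Throughout the stage, $w=\mathcal D(\Sigma_1+\Sigma_2)$, where

$$\Sigma_1=-\hat S\delta_0-\sum\nu_j\,e\otimes e$$

and the sum runs over all batches and cells. By (B1), (2.1) and (5.1)–(5.3),

$$[\Sigma_2]_1\le\Lambda^C\big(\eta\,G*\hat\rho+U\,(K*\hat\rho)+(K*\hat\rho)^2\big)\le\Lambda^C\eta\hat\rho .$$

At the end of the stage, $w=-\mathbb P\operatorname{div}S'$, where $S'$ is the traceless part of $-\int P_{\Lambda^\beta-t}(\Sigma_1+\Sigma_2)(dt)$.

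The traceless part of $\Sigma_1$ is supported in times $O(1)$ and has space-time integral zero over each cell. By the bounds on $\nabla P_t$ and $\partial_tP_t$ in (2.2),

$$[S']_1\lesssim\Lambda^{-1}G_\Lambda*\hat\rho+\Lambda^C\eta\,G*\hat\rho\lesssim\Lambda^{-1}\hat\rho .$$

During the wait, the stress is $-u\odot v-v\otimes v$, which is smooth by (5.3). Thus $\|\nabla^kS'\|_\infty\lesssim\Lambda^C\max\hat\rho\le L^{C'}\min\hat\rho$. By (2.4),

$$[\nabla^kS']\lesssim\Lambda^{-1/2}\hat\rho .$$

So the next stage can start with $\Lambda^{-1/2}\hat\rho$ in place of $\hat\rho$.

Perform $\lceil2N\varepsilon^{-4}\rceil$ stages. They fit in $I$, because $\beta<3$ and $|I|\ge\Lambda^4$. Then let $w$ evolve by $P_t$, and set it to zero at the right endpoint of $I$.

The original impulse has now been replaced by three things:

- the trains $F$ of all the batches;
- a function of size $\lesssim mL^{-N}$;
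- a final impulse of size $\lesssim mL^{-N}$.

Put $m^\sharp=\min(1,L^3m)$. Every batch has $\bar a\le m^\sharp$. Therefore (B2) and (5.3) give

$$\|\nabla^kw\|_\infty\lesssim\Lambda^Cm^\sharp L^{\beta-1}(\Lambda^6L)^k,\qquad[w]\le L^CK*\rho.\tag{5.4}$$

### Step 3. The start times

In each batch, divide the cells into $\lceil L^D/\mathsf n\rceil$ groups. Assign each cell in turn to a group for which the current value of $\sum a_j^q$ is smallest. Then every group satisfies

$$\sum_{j\in\text{group}}a_j^q\le\mathsf nL^{-D}\|a\|_q^q+\|a\|_\infty^q.\tag{5.5}$$

Start successive groups $\mathsf n$ grid steps apart, beginning at the first positive grid time. This takes time $\lesssim\eta^{-6}L^D\tau'\ll1$, since $D\le\beta$.

By (B3), each grid time carries impulses from at most $\eta^{-4}$ groups, all from one batch. At most $\eta^{-C}L^D$ grid times in $I$ carry an impulse of $F$.

### Step 4. The new state

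Let $\hat L=\lambda_{n+1}/\lambda_n$. Let $\mathsf P$ be a smooth Fourier cutoff equal to one on $|\xi|\le\hat L$ and supported in $|\xi|\le2\hat L$. Put $\hat u=u+\mathsf Pw$, and write $\mathcal N(w)=u\odot w+w\otimes w$.

Call a term *negligible* if its $|\cdot|_*$ norm in level-$(n+1)$ units is at most $mL^{C-N}$. The stress of $\hat u$ arising from $I$ consists of $\mathsf PF$, the projections of the two small terms from Step 2, and

$$(1-\mathsf P)S\,\delta_0+\mathcal N(\mathsf Pw)-\mathsf P\mathcal N(w).$$

Everything except $\mathsf PF$ is negligible. Indeed, (H1) shows that the rescaled norms of $(1-\mathsf P)u$ and $m^{-1}(1-\mathsf P)S$ are smaller than any fixed negative power of $L$. So we may replace $u$ by $\mathsf Pu$ in $\mathcal N(\mathsf Pw)$. The remaining difference has spectrum in $|\xi|\le4\hat L$. Its supremum is smaller than $m$ times any fixed negative power of $L$, by (5.4) and $\Lambda^6L/\hat L\le\eta$.

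In level-$(n+1)$ units, (5.4) also gives

$$|\hat u|_*\le\Lambda^C\Gamma^{1-\beta}\le\eta_{n+1}/2.$$

Restart $\hat u$ on each new window, and call the result $u_{n+1}$. This changes the field negligibly and adds negligible impulses.

For a new window $I'\subset I$, let $m_{I'}$ be the largest of the following:

- $L^{-N/2}m_I$;
- $m^\sharp$, if the left endpoint of $I'$ carries an impulse of $F$;
- $L^{-N/2}m_{I^-}$, if $I'$ immediately follows the preceding old window $I^-$.

We use this definition for inactive $I$ too. There are at most $L^{20/\varepsilon}$ new cells. Hence the negligible impulses satisfy (H1) and (H2) with a power of $L$ to spare.

Put $\hat l=\hat L/R$, which is comparable to $\Gamma l$. By (B3), an impulse of $\mathsf PF_j$ is bounded in level-$(n+1)$ units by $\Lambda^C\eta^6\rho_j'$, where

$$\rho_j'=\bar a_j\big\langle\big(z/\hat l,\ y/(h\hat l)\big)\big\rangle^{-20}.$$

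We have $\sum_j\rho_j'\lesssim m^\sharp$ and $\Lambda^C\eta^6\ll\eta_{n+1}^4$. This proves (H1).

### Step 5. The Morrey bound

Let $d=3$. By (H3), (5.2) and (5.3), both $U$ and $[v]$ have Morrey norm $\lesssim L^{1/2}$. Magnification by $\hat L$ multiplies this bound by $\hat L^{-1/2}$. So $u+\mathsf Pv$ contributes $O(1)$ at level $n+1$.

At any fixed time, (B4) shows that $\mathsf Pg$ contributes at most $\eta^{-C}l\,\hat l^{-1/2}\le l^{1/2}$. Apply (2.5) on the new window to get

$$\|U_{I'}\|_{\mathcal M}\le\Lambda^Cl^{1/2}\le L_{n+1}^{1/2}.\tag{5.6}$$

Here $l$ belongs to the batch running at the left endpoint of $I'$, and $l=1$ if there is none. The argument includes inactive $I$, and it proves (H3).

### Step 6. The sparsity bound

We claim that, at level $n+1$, each impulse at the left endpoint of $I'$ satisfies

$$\big\|\rho_j'+U_{I'}(K*\rho_j')\big\|_q^q\le\Gamma^C\bar a_j^q\,l^D/\mathsf n\le\Gamma^Ca_j^qL^D/\mathsf n.\tag{5.7}$$

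The second inequality follows from $q\kappa=D$.

For the first, let $\mathsf v=h^{d-1}\hat l^d$. Then $\|\rho_j'\|_q^q\lesssim\bar a_j^q\mathsf v$, and $\mathsf v\le\Gamma^Cl^D/\mathsf n$ by (4.1). If $d=2$, then $\|K\|_q\lesssim1$ because $q>\frac23$, and (5.7) follows.

If $d=3$, let $\mathcal C$ be the cylinder $|z|\le\hat l$, $|y|\le h\hat l$. We estimate $\|U_{I'}(K*1_{\mathcal C})\|_q^q$, where $q=\frac23$.

- For $|x|\le4\hat l$, we have $K*1_{\mathcal C}\lesssim\langle y/(h\hat l)\rangle^{-3}$. Since $U_{I'}\le1$, this region contributes $\lesssim\mathsf v\log L$.
- On a dyadic shell $|x|\approx r\ge4\hat l$, we have $K*1_{\mathcal C}\lesssim\mathsf vr^{-4}$. By Hölder's inequality and (5.6), the shell contributes at most a constant times
$$(\mathsf vr^{-4})^{2/3}\big(r^{5/2}\|U_{I'}\|_{\mathcal M}\big)^{2/3}r\le\Gamma^Cl^{5/3}.$$
There are $O(\log L)$ shells.

The total is at most $\Gamma^Cl^2$. Finally, dominate $\rho_j'$ by a constant times $\bar a_j\sum_{k\ge0}2^{-20k}1_{2^k\mathcal C}$. Dilation increases the preceding bounds by at most $2^{3k}$, and the dilates that exceed the period contribute $O(\bar a_j^q)$. Subadditivity proves (5.7).

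Sum (5.7) over the impulses at one grid time. By (5.5) and (5.2), the result is at most

$$\Gamma^C\big(\|a\|_q^q+L^D\|a\|_\infty^q\big)\le\Gamma^Cm^qL^3\ll m_{I'}^qL_{n+1}^3 .$$

This proves (H2), so $u_{n+1}$ is a state.

### Step 7. The increments

By (5.2) and (5.4), $\|w(t)\|_{L^p}\le L^Cm$ in level-$n$ units for all $p\in[1,\infty]$. The spectrum of $\mathsf Pw$ lies in $|\xi|\le2\hat L$, and the restart correction is negligible. Returning to the original units gives (P1).

Each old window contains at most $L^4$ new ones. By Step 3 and the definition of $m_{I'}$,

$$\sum m_{I'}^\varepsilon\le\big(\eta^{-C}L^{D+3\varepsilon}+2L^{4-\varepsilon N/2}\big)\sum m_I^\varepsilon\le L^{D+4\varepsilon}\sum m_I^\varepsilon .$$

The same definition gives the location of the active windows. This proves (P2).

By (B1) and (5.3), the masses of $w\otimes w$ and $F$ on $I$ are at most

$$\Lambda^C\|\rho\|_1\le\Lambda^C\big(\|[S]\|_1+\lambda^{d-10}\big).$$

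In level-$(n+1)$ units, $\|[\mathsf Pf]\|_1\lesssim\|f\|_{L^1}$. Sum over the $O(\lambda^\beta)$ old windows and return to the original units. This proves (P3), and completes the proofs of Proposition 3 and Theorem 1. ∎
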